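\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
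\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\USp}{USp}
\DeclareMathOperator{\ST}{ST}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Sato--Tate over arbitrary number fields]{The Sato--Tate conjecture for twists of $y^2=x^8-14x^4+1$ over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the generalized Sato--Tate conjecture for every twist of the genus $3$ curve $y^2=x^8-14x^4+1$ over every number field. More generally, let $E$ be a non-CM elliptic curve over any number field $K$, with totally real $j$-invariant. We show that the Frobenius angles of $E$ follow the Sato--Tate law and are independent of the Artin symbols in every finite Galois extension of $K$.
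\end{abstract}
\maketitle

\section{Introduction}

This paper proves the generalized Sato--Tate conjecture for every twist of the curve
\[
C_0\colon y^2=x^8-14x^4+1
\]
over every number field. The case of $\Q$ is the main theorem of Arora, Cantoral-Farf\'an, Landesman, Lombardo, and Morrow \cite{ACLLM}. Over a general number field, the difficulty comes from the elliptic curve in the Jacobian. Most of our work goes into showing that an elliptic curve over $\Q$, or over any totally real field, satisfies the Sato--Tate conjecture after an arbitrary finite extension of the ground field.

We state the conjecture in \S\ref{ss:conj} and review what is known in \S\ref{ss:earlier}. The facts we need about $C_0$ are in \S\ref{ss:curve}, and our results are in \S\ref{ss:main}.

\subsection{The conjecture}\label{ss:conj}
Let $A$ be an abelian variety of dimension $g$ over a number field $K$. Its \textbf{Sato--Tate group} $\ST(A)\subset\USp(2g)$ is a maximal compact subgroup of the complexified symplectic part of its $\ell$-adic monodromy group. Each prime $\fp$ of good reduction gives a conjugacy class $s_\fp$ in $\ST(A)$, whose characteristic polynomial is the normalized $L$-polynomial of $A$ at $\fp$; see \cite[Chapter 8]{Ser12}. Primes are always ordered by norm.

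\begin{conjecture}[Generalized Sato--Tate]\label{conj:ST}
The classes $s_\fp$ are equidistributed for the image of the Haar measure of $\ST(A)$ on its space of conjugacy classes.
\end{conjecture}

This implies the form of the conjecture used in \cite{ACLLM}, which concerns one coefficient of the $L$-polynomial at a time. For a non-CM elliptic curve $E$ the group is $\SU(2)$, and we denote the class of $\fp$ by $x_\fp$.

\subsection{Earlier work}\label{ss:earlier}
For elliptic curves, Conjecture~\ref{conj:ST} is known over totally real fields \cite{BGHT,BGG} and over CM fields \cite{ACC}. Newton and Thorne \cite{NT} proved the automorphy of all symmetric powers of non-CM newforms of weight at least $2$. In dimension $3$, Fit\'e, Kedlaya, and Sutherland \cite{FKS} classified the Sato--Tate groups. Fit\'e and Guitart \cite{FG} proved the conjecture for abelian threefolds over totally real fields that are geometrically isogenous to the cube of an elliptic curve. This covers all twists of $C_0$ over totally real fields, and it is the closest predecessor of our main theorem.

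The independence of $x_\fp$ from the Artin symbol in a Galois extension was studied by Murty and Murty \cite{MM} and by Wong \cite{Wong}. Their results cover solvable extensions, composita of an abelian and a totally real extension, and extensions that satisfy the strong Artin conjecture; see \cite[\S1.1]{Yang} for a recent account. These methods reach the fields contained in a solvable extension of a totally real field, and some others whose Artin representations are known to be automorphic. As far as we know, they do not give the conjecture for any non-CM elliptic curve, or any twist of $C_0$, over a field such as $\Q[x]/(x^7-x-1)$.

\subsection{The curve and its twists}\label{ss:curve}
A \textbf{twist} of $C_0$ over $K$ is a curve over $K$ that is isomorphic to $C_0$ over $\overline K$. We use the following facts from \cite[\S\S1, 3, 4]{ACLLM}. The Jacobian of $C_0$ is geometrically isogenous to the cube of a non-CM elliptic curve. The geometric automorphism group of $C_0$ acts on a basis of differentials as the group $\{\pm1\}\times S_4$ of signed $3\times3$ permutation matrices, where $S_4\subset\SO(3)$. Finally, all automorphisms of the twist
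\[
C'\colon\quad x^2+y^2+z^2=0,\qquad -2t^2=x^4+y^4+z^4
\]
in $\PP(1,1,1,2)$ are defined over $\Q$.

\subsection{Main results}\label{ss:main}

\begin{thmx}\label{thm:A}
Let $K$ be any number field.
\begin{enumerate}
\item Up to conjugacy in $\USp(6)$, the Jacobians of the twists of $C_0$ over $K$ have exactly nine Sato--Tate groups. They are the groups $\SU(2)\otimes H$, one for each isomorphism type of subgroup $H\subset S_4$.
\item Conjecture~\ref{conj:ST} holds for the Jacobian of every twist of $C_0$ over $K$.
\end{enumerate}
\end{thmx}

Part (1) is proved as over $\Q$. Part (2) rests on the following theorem.

\begin{thmx}\label{thm:B}
Let $K$ be any number field, let $E/K$ be a non-CM elliptic curve whose $j$-invariant is totally real, and let $L/K$ be any finite Galois extension. Then the classes $(x_\fp,\Frob_\fp)$ are equidistributed for the Haar measure of $\SU(2)\times\Gal(L/K)$.
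\end{thmx}

\begin{corx}\label{cor:C}
With $K$ and $E$ as in Theorem~\ref{thm:B}, Conjecture~\ref{conj:ST} holds for every abelian variety over $K$ that is geometrically isogenous to a power of $E$.
\end{corx}

These results are unconditional. We obtain no error term, and the method does not treat elliptic curves with arbitrary $j$-invariant.

\begin{remark}[The method]
We weight the orbital integrals of Jacquet and Rallis \cite{JR} by local characters that encode the Frobenius eigenvalues of $E$. The product of these characters is not automorphic, so there is no trace formula. Nevertheless the sum of the regular orbital integrals satisfies a Poisson summation formula (Proposition~\ref{prop:poisson}). Its terms are grouped by monic polynomials $P$ of degree $d$.

We use this formula twice. First, it relates polynomials with complex roots to totally real ones, and so carries modularity from totally real fields to all number fields. Second, it relates $P=T^d$ to separable polynomials. The terms with $P=T^d$ produce the $L$-function of $\Sym^dE$, which is thereby shown to be entire (Theorem~\ref{thm:sym}). No automorphy theorem beyond $\GL_2$ is needed.

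The partial Fourier transforms and the Weil representation on the Jacquet--Rallis space come from the work of W.~Zhang \cite{Zh14,Zh21}, who also related its regular nilpotent orbital integrals to Tate integrals \cite{Zh14b}. Our induction on $d$ is modelled on the local argument of Beuzart-Plessis \cite{BP}. Base change of newforms to totally real fields goes back to Dieulefait \cite{Die}; we obtain the form we need from Taylor's potential modularity argument \cite{Tay}.
\end{remark}

\subsection{Organization}
Section~\ref{s:back} recalls the Whittaker functions attached to $E$. In Section~\ref{s:sum} we prove the summation formula. We apply it to base change in Section~\ref{s:bc} and to symmetric powers in Section~\ref{s:sym}. Section~\ref{s:ST} deduces the main results.

\section{Background}\label{s:back}

We fix conventions and recall a description of Whittaker models from \cite{JL}.

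Let $F$ be a number field, with adeles $\A$ and standard additive character $\psi$. Fourier transforms use self-dual measures. At finite places, Haar measures on multiplicative and general linear groups give volume $1$ to the integral points. We write $\cS$ for Schwartz--Bruhat spaces. Archimedean representations are smooth Fr\'echet representations of moderate growth, and their tensor products are completed.

Let $E/F$ be a non-CM elliptic curve. For a finite extension $K/F$, the local Langlands correspondence attaches to $E_K$ a representation $\pi_K=\otimes_w\pi_w$ of $\GL_2(\A_K)$, normalized to have trivial central character.

\begin{defn}
We say that $E$ is \textbf{modular over $K$} if $\pi_K$ is cuspidal automorphic. We say that $E/F$ is \textbf{locally induced} if $\pi_F$ has no supercuspidal component.
\end{defn}

Until the end of Section~\ref{s:sym} we assume that $E/F$ is locally induced. Then $\pi_v$ is the generic irreducible subrepresentation of the normalized induction of a pair $(\mu_v,\mu_v^{-1})$. At a place of potentially good reduction, $\mu_v$ is unitary and the induction is irreducible. At all other places $\mu_v^2=|\cdot|_v$, and we call these places \textbf{special}. At archimedean places we take $\mu_v=|\cdot|_v^{1/2}$.

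Let $k=F_v$ and $\mu=\mu_v$, and let $R$ be a finite \'etale $k$-algebra. Give $R$ the characters $\mu_R=\mu\circ N_{R/k}$ and $\psi\circ\tr_{R/k}$, and put $|y|_R=|N_{R/k}y|$. Let $I_R$ be the representation of $\GL_2(R)$ induced from $(\mu_R,\mu_R^{-1})$, and let $\pi_R$ be its generic irreducible subrepresentation. For $R=K\otimes F_v$ we have $\pi_R=\otimes_{w\mid v}\pi_w$. Write $W_f(y)$ for the value at $\diag(y,1)$ of the Whittaker function of $f\in I_R$. This function of $y\in R^\times$ determines $f$.

The group $\SL_2(R)$ acts on $\cS(R^2)$ by the Weil representation of the quadratic form $\xi\eta$. By \cite[\S\S3, 5, 6]{JL}, there is a continuous $\SL_2(R)$-equivariant surjection $\cS(R^2)\to I_R$, $\Phi\mapsto f_\Phi$, such that
\begin{equation}\label{eq:whit}
W_{f_\Phi}(y)=|y|_R^{1/2}\int_{R^\times}\Phi(y/t,t)\,\mu_R(t^2/y)\,d^\times t .
\end{equation}
For unramified data, it sends the characteristic function of $\cO_R^2$ to the normalized spherical vector.

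\begin{lemma}\label{lem:rankone}
Let $v$ be special. Up to a constant, $\mu_R(y)|y|_R^{-1/2}W_{f_\Phi}(y)$ equals $\int_R\Phi(y/t,t)\,dt$, which is continuous on all of $R$. It vanishes on $R\smallsetminus R^\times$ if and only if $f_\Phi\in\pi_R$.
\end{lemma}

\begin{proof}
The formula follows from $\mu_R^2=|\cdot|_R$, and continuity from dominated convergence. If $R$ is a field, the value $\int\Phi(0,t)\,dt$ at $y=0$ is a nonzero $\SL_2(R)$-invariant functional on $I_R$. Since $I_R/\pi_R$ is one-dimensional, its kernel is $\pi_R$. In general, apply this to each factor of $R$.
\end{proof}

For a finite \'etale $F$-algebra $K$ and $f\in\pi_K$, put
\[
\theta(f)=\sum_{y\in K^\times}W_f(y).
\]
The sum converges absolutely and is continuous in the archimedean component of $f$. It is invariant under the group $B(K)$ of upper triangular matrices. If $E$ is modular over each factor of $K$, the Fourier expansion of cusp forms shows that $\theta$ is invariant under $\GL_2(K)$ \cite[\S11]{JL}.

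\section{A summation formula for orbital integrals}\label{s:sum}

The main result of this section is Proposition~\ref{prop:poisson}. It requires two local conditions on test functions, which we study in \S\ref{ss:cusp} and \S\ref{ss:good}.

\subsection{Orbital integrals}
Let $\cV_d$ be the space of triples $x=(X,\xi,\eta)$, where $X\in\gl_d$, $\xi$ is a column vector, and $\eta$ is a row vector. The group $G=G_d=\GL_d$ acts by $gx=(gXg^{-1},g\xi,\eta g^{-1})$. The \textbf{invariants} of $x$ are the polynomials
\[
P(T)=\det(T-X),\qquad Q(T)=P(T)\,\eta(T-X)^{-1}\xi,
\]
with $\deg Q<d$. We call $X$ \textbf{separable} if $P$ is separable. Put
\[
\delta_+(x)=\det(\xi,X\xi,\dots,X^{d-1}\xi),\qquad
\delta_-(x)=\det(\eta;\eta X;\dots;\eta X^{d-1}).
\]
Then $\delta_\pm(gx)=(\det g)^{\pm1}\delta_\pm(x)$, and $\Delta=\delta_+\delta_-$ is the resultant of $P$ and $Q$ up to sign. We call $x$ \textbf{regular} if $\Delta\ne0$. Over any field, the points with given coprime invariants form one free $G$-orbit.

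For $\phi\in\cS(\cV_d(k))$ and regular $x$, define
\[
\Orb(\phi;x)=\Orb(\phi;P,Q)=\int_{G(k)}\phi(gx)\,\mu\Bigl(\frac{\delta_-(gx)}{\delta_+(gx)}\Bigr)dg .
\]
We use the two partial Fourier transforms
\begin{align*}
\widehat\phi(Y,\xi,\eta)&=\int\phi(X,\xi,\eta)\,\psi(\tr XY)\,dX,\\
\cF\phi(X,\xi,\eta)&=\int\phi(X,\xi_1,\eta_1)\,\psi(\eta\xi_1+\eta_1\xi)\,d\xi_1\,d\eta_1 .
\end{align*}
Let $r$ be the Weil representation of $\SL_2(k)$ in the variables $(\xi,\eta)$. Upper unipotent matrices act by multiplication by $\psi(b\eta\xi)$, and the Weyl element acts by $\cF$. The operators $r(\gamma)$ commute with $\phi\mapsto\widehat\phi$.

A global test function is a product $\phi=\otimes_v\phi_v$ in which almost every $\phi_v$ is the characteristic function of $\cV_d(\cO_v)$. We set
\[
\Theta(\phi)=\sum_{(P,Q)}\Orb(\phi;P,Q),\qquad \Orb(\phi;P,Q)=\prod_v\Orb(\phi_v;P,Q),
\]
where the sum is over coprime pairs of invariants with coefficients in $F$. The part of the sum with $P$ fixed is denoted $\Theta_P(\phi)$.

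\begin{lemma}\label{lem:conv}
Fix the finite part $\phi_f$. For real $\tau\geq1$ put $\phi_\tau=\phi_\infty(X,\tau\xi,\eta)\otimes\phi_f$. For each $A>0$ there is a continuous seminorm $\nu$ such that
\[
\sum_{(P,Q)}|\Orb(\phi_\tau;P,Q)|\le\nu(\phi_\infty)\,\tau^{-A}.
\]
\end{lemma}

\begin{proof}
Only pairs with coefficients in a fixed fractional ideal contribute. Write $\|\cdot\|$ for one plus the largest archimedean absolute value of a coordinate. Since $\Delta$ is a nonzero element of a fixed fractional ideal, the numbers $|\Delta|_v^{\pm1}$ for $v\mid\infty$ are polynomially bounded in $\|(P,Q)\|$.

Parametrize the points $x$ of an orbit by $g=(\xi,X\xi,\dots,X^{d-1}\xi)\in G$. Both $g$ and $\Delta g^{-1}$ are polynomial in $x$. So on the support of $\phi_f$, the lattice $g\widehat\cO^d$ lies between $N\Delta\widehat\cO^d$ and $N^{-1}\widehat\cO^d$ for a fixed integer $N$. The number of such lattices and the weight $\mu(\delta_-/\delta_+)$ are polynomially bounded in $\|(P,Q)\|$. Hence so is the finite part of the orbital integral.

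Up to a power of $\tau$, the archimedean part is $\Orb(\phi_\infty;P,\tau Q)$. On this orbit $\|g\|$, $\|g^{-1}\|$, the weight, and $\|(P,\tau Q)\|$ are polynomially bounded in $\|x\|$. Therefore the integral is at most $\nu'(\phi_\infty)\|(P,\tau Q)\|^{-A'}$ for any $A'$ and a suitable seminorm $\nu'$. Since $Q\neq0$, we have $\|(P,\tau Q)\|\gg\tau$, and the lemma follows.
\end{proof}

\subsection{Two reductions}
We can evaluate an orbital integral by fixing either $X$ or $(\xi,\eta)$. In each case we integrate over a quotient $G/H$ along a measurable section $s$. We choose $s$ bounded on compact sets and, for archimedean $k$, with $s$ and $s^{-1}$ of polynomial growth. The resulting functions are then Schwartz--Bruhat.

First let $X$ be separable and $R=k[X]$. Identify the column vectors with $R$ as an $R$-module, and the row vectors with $R$ through the trace form. Put
\[
\phi_X(\xi,\eta)=\int_{G/R^\times}\phi\bigl(s(X,\xi,\eta)\bigr)\mu(\det s)^{-2}\,ds,
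\qquad f(\phi,X)=f_{\phi_X}\in I_R .
\]
The regular orbits above the characteristic polynomial of $X$ are represented by $(X,y,1)$ with $y\in R^\times$. By \eqref{eq:whit},
\begin{equation}\label{eq:descent}
\Orb(\phi;(X,y,1))=\mu\bigl((\delta_-/\delta_+)(X,1,1)\bigr)\,|y|_R^{-1/2}\,W_{f(\phi,X)}(y).
\end{equation}
So $f(\phi,X)$ does not depend on the section. It is continuous as $X$ varies among the separable elements of $R$, and locally constant if $k$ is nonarchimedean. It satisfies $f(r(\gamma)\phi,X)=\gamma f(\phi,X)$.

Next let $d\geq2$, and let $e$ and $e^*$ be the last standard column and row vectors. Every point with $c=\eta\xi\neq0$ is conjugate to a point
\begin{equation}\label{eq:block}
x=(X,e,ce^*),\qquad X=\begin{pmatrix}X'&\xi'\\ \eta'&t\end{pmatrix}.
\end{equation}
Let $(P',Q')$ be the invariants of $x'=(X',\xi',\eta')\in\cV_{d-1}$. Then
\begin{equation}\label{eq:euclid}
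Q=cP',\qquad P=(T-t)P'-Q'.
\end{equation}
Also $\delta_+(x)=\pm\delta_+(x')$ and $\delta_-(x)=\pm c^d\delta_-(x')$, with the same sign. Define the \textbf{slices} of $\phi$ by
\[
\phi^{c,t}(x')=\phi^c(X)=\mu(c)^d\int_{G_d/G_{d-1}}\phi(sx)\,\mu(\det s)^{-2}\,ds .
\]
Then
\begin{equation}\label{eq:slice}
\Orb(\phi;x)=\Orb(\phi^{c,t};x').
\end{equation}
The Fourier transform on $\gl_d$ commutes with conjugation, so it takes $\phi^c$ to $(\widehat\phi)^c$. In the coordinates \eqref{eq:block}, this says that
\begin{equation}\label{eq:hook}
(\widehat\phi)^{c,t}=\int_k\widehat{\cF\phi^{c,t_1}}\;\psi(tt_1)\,dt_1 .
\end{equation}
For global data, both reductions preserve the characteristic function of the integral points at almost all places, where we take integral sections.

\subsection{Cuspidal test functions}\label{ss:cusp}

\begin{defn}
A local test function $\phi$ is \textbf{cuspidal} if $f(\phi,X)\in\pi_{k[X]}$ for every separable $X$. A global test function is cuspidal if all its factors are.
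\end{defn}

The condition is empty unless $v$ is special. Let $\phi$ be global and cuspidal, and let $X\in\gl_d(F)$ be separable with characteristic polynomial $P$. By \eqref{eq:descent} and the product formula,
\begin{equation}\label{eq:fibre}
\Theta_P(r(\gamma)\phi)=c_X\,\theta\bigl(\gamma\cdot\otimes_vf(\phi_v,X)\bigr)\qquad(\gamma\in\SL_2(F)),
\end{equation}
with $c_X\neq0$ independent of $\phi$ and $\gamma$. If $E$ is modular over each factor of $F[X]$, this expression is independent of $\gamma$.

\begin{lemma}\label{lem:cusp}
The cuspidal functions form a closed subspace of $\cS(\cV_d(k))$. It is stable under $r$ and under scaling of $\eta$, and it contains every test function with compact support in the regular set. If $\phi$ is cuspidal, then so are $\widehat\phi$ and all slices of $\phi$.
\end{lemma}

\begin{proof}
We may assume that $v$ is special. The map $(X,y)\mapsto(P,Q)$, for separable $X\in R$ and $y\in R$, is a local homeomorphism. So by \eqref{eq:descent} and Lemma~\ref{lem:rankone}, the function $\mu(\Delta)\Orb(\phi;P,Q)$ has a continuous extension $\Orb^*(\phi;P,Q)$ to all pairs with $P$ separable. Moreover, $\phi$ is cuspidal exactly when this extension vanishes on $\Delta=0$. The assertions in the first two sentences follow from this and the equivariance of $f(\phi,X)$. By \eqref{eq:slice} and continuity,
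\begin{equation}\label{eq:star}
\Orb^*(\phi;P,Q)=\mu(c)^d\Orb^*(\phi^{c,t};P',Q')
\end{equation}
whenever $P$ and $Q$ are both separable and $\deg Q=d-1$.

Let $\phi$ be cuspidal. Take $(c,t,P',Q')$ with $P'$ separable and $\Delta=0$, and let $D=\gcd(P,Q)$. Then $D$ is separable and nonconstant. By perturbing $P/D$ we can make $P$ separable, while keeping $Q$ and the common factor $D$. At the perturbed points \eqref{eq:star} vanishes. By continuity in $(t,Q')$, the slices are cuspidal.

We prove that $\widehat\phi$ is cuspidal by induction on $d$. Let $P$ be separable and $\Delta=0$. Suppose first that $Q\ne0$, so $d\geq2$. By \eqref{eq:hook} and induction, the slices of $\widehat\phi$ are cuspidal. By perturbing $Q/D$ we can make $Q$ separable of degree $d-1$. Hence \eqref{eq:star} and continuity give $\Orb^*(\widehat\phi;P,Q)=0$.

Suppose now that $Q=0$. By Lemma~\ref{lem:rankone}, $\Orb^*(\phi;P,0)$ is a nonzero multiple of the ordinary orbital integral at $X$ of
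\[
\phi_0(X)=\int\phi(X,0,\eta)\,d\eta .
\]
Thus all regular semisimple orbital integrals of $\phi_0$ vanish. By Harish-Chandra \cite{HC65,HC99}, the Fourier transform of such an orbital integral is given by a locally integrable invariant function, tempered in the archimedean case. The Weyl integration formula then shows that the regular semisimple orbital integrals of $\widehat{\phi_0}=(\widehat\phi)_0$ vanish too.
\end{proof}

\subsection{Good test functions}\label{ss:good}
Here $k$ is nonarchimedean. The next condition removes all degenerate terms from the induction in Proposition~\ref{prop:poisson}.

\begin{defn}
Every function in $\cS(\cV_1(k))$ is \textbf{good}. For $d\geq2$, a function $\phi\in\cS(\cV_d(k))$ is good if it is supported on $\eta\xi\ne0$ and the following holds for all $g\in G(k)$, $c\neq0$, and $t$. With $x$ as in \eqref{eq:block}, the function $x'\mapsto\phi(gx)$ is supported where $X'$ is separable, and its image under $\cF$ is good.
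\end{defn}

The good functions form a $G(k)$-stable vector space. It is stable under scaling of $\xi$ and of $\eta$, and under multiplication by locally constant functions of $(\xi,\eta)$.

Call $x$, or $(P,Q)$, \textbf{generic} if $Q$ and the later remainders in the Euclidean algorithm for $(P,Q)$ are separable of degrees $d-1,d-2,\dots,0$. This is a Zariski open condition that implies regularity. By \eqref{eq:euclid}, the point \eqref{eq:block} is generic if and only if $X'$ is separable and $x'$ is generic.

\begin{lemma}\label{lem:good}
\leavevmode
\begin{enumerate}
\item For each monic $P\in k[T]$ of degree $d$ there is a generic pair $(P,Q)$.
\item If $h\in\cS(\cV_d(k))$ is supported on generic points, then $\psi(\lambda\tr X^2/2)\,h$ is good for all $\lambda\in k$ of sufficiently large absolute value.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The monic Laguerre polynomials $p_j$ with parameter $-d$ satisfy
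\[
p_{j+1}=(T-2j-1+d)p_j-j(j-d)p_{j-1},\qquad Tp_j''+(1-d-T)p_j'+jp_j=0 .
\]
We have $p_d=T^d$, and $p_j(0)=(d-1)\cdots(d-j)\ne0$ for $j<d$. The differential equation shows that nonzero roots of $p_j$ are simple. So $(T^d,p_{d-1})$ is generic. By openness, $(\epsilon^dP(T/\epsilon),p_{d-1})$ is generic for small $\epsilon\neq0$, and we rescale $T$.

(2) We use induction on $d$. Up to the action of $G_{d-1}(k)$ and constant factors, the functions in the definition have the form
\[
\psi(\lambda\tr X'^2/2)\,\psi(\lambda\eta'\xi')\,h'(x').
\]
Here $h'$ runs through a finite set, independent of $\lambda$, of functions supported on generic $x'$ with $X'$ separable. For large $|\lambda|$, the image under $\cF$ is
\[
|\lambda|^{1-d}\,\psi(-\eta'\xi'/\lambda)\,\psi(\lambda\tr X'^2/2)\,h'(X',-\xi'/\lambda,-\eta'/\lambda).
\]
To see this, complete the square and integrate over the cosets of a lattice under which $h'$ is invariant. Only the coset of the critical point contributes. The displayed function is good by induction and the stability properties above.
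\end{proof}

\subsection{The summation formula}

\begin{prop}\label{prop:poisson}
Suppose that $E$ is modular over every extension of $F$ of degree less than $d$. Let $\phi$ be a cuspidal global test function on $\cV_d$ that is good at some finite place $u$. Then $\Theta(\phi)=\Theta(\widehat\phi)$.
\end{prop}

\begin{proof}
For $d=1$ this is Poisson summation in $X$. Let $d\geq2$. Both $\phi_u$ and $\widehat\phi_u$ are supported on $\eta\xi\neq0$. So \eqref{eq:slice} gives
\[
\Theta(\phi)=\sum_{c\in F^\times}\sum_{t\in F}\Theta(\phi^{c,t}),
\]
and likewise for $\widehat\phi$.

Each $\phi^{c,t}$ is cuspidal by Lemma~\ref{lem:cusp}. Its factor at $u$ is a finite linear combination of the functions in the definition of goodness. Thus only separable $P'$ contribute to $\Theta(\phi^{c,t})$ and $\Theta(\cF\phi^{c,t})$, and $\cF\phi^{c,t}$ is good at $u$. By \eqref{eq:fibre} and then by induction,
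\[
\Theta(\phi^{c,t})=\Theta(\cF\phi^{c,t})=\Theta\bigl(\widehat{\cF\phi^{c,t}}\bigr).
\]
By Lemma~\ref{lem:conv}, the last expression is a Schwartz--Bruhat function of $t\in\A$. By \eqref{eq:hook}, its Fourier transform is $\Theta((\widehat\phi)^{c,t})$. Apply Poisson summation in $t$ and sum over $c$.
\end{proof}

\section{From totally real fields to all number fields}\label{s:bc}

The goal of this section is the following proposition, which supplies the hypothesis of Theorem~\ref{thm:sym}.

\begin{prop}\label{prop:bc}
Let $F$ be totally real, and let $E/F$ be non-CM and locally induced. If $E$ is modular over every totally real finite extension of $F$, then it is modular over every finite extension of $F$.
\end{prop}

We will use test functions for which only totally real polynomials contribute to $\Theta(\widehat\phi)$. We first show that these give enough vectors at the complex places.

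\subsection{Test functions at a real place}
Let $\cC_d$ be the space of $\phi\in\cS(\cV_d(\R))$ with the following two properties.
\begin{enumerate}
\item $\widehat\phi(Y,\xi,\eta)=0$ for $Y$ outside a compact set of matrices with $d$ distinct real eigenvalues.
\item For each such $Y$, in coordinates given by an eigenbasis, $\int\widehat\phi(Y,\xi,\eta)\,d\eta_i=0$ whenever $\xi_i=0$.
\end{enumerate}
By Lemma~\ref{lem:rankone} and its proof, $\widehat\phi$ is cuspidal and $\cC_d$ is stable under $r$. By Lemma~\ref{lem:cusp}, $\phi$ is cuspidal as well. Regard $i\in\C$ as an element of $\gl_2(\R)$, and let $\cM\subset\pi_\C$ be the closure of $\{f(\phi,i):\phi\in\cC_2\}$. This subspace is stable under $\SL_2(\R)$.

The representation $\pi_\C$ is the quotient of $C^\infty(\PP^1(\C))$ by the constants, and it is the only irreducible quotient of that space. Write $[h]$ for the class of $h$. For $h\in\cS(\C)$, uniqueness of Whittaker functionals gives $W_{[h]}(y)=|y|_\C\,\widehat h(y)$, after a normalization.

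\begin{lemma}\label{lem:complex}
Let $A\subset\GL_2(\C)$ be the torus fixing two distinct points $p,p'\in\PP^1(\R)$. The closed span of $A\cM$ contains $[h]$ for every $h\in C_c^\infty(\PP^1(\C)\smallsetminus\{p,p'\})$.
\end{lemma}

\begin{proof}
Using $\SL_2(\R)$, we may assume $\{p,p'\}=\{0,\infty\}$. Write $y=y_1+iy_2$. We claim that
\begin{equation}\label{eq:claim}
[h]\in\cM\quad\text{if}\quad\widehat h(y)=\alpha(2y_1)\,\beta(-y_2/y_1),\qquad\alpha,\widehat\beta\in C_c^\infty(\R^\times).
\end{equation}

Choose $\Phi\in\cS(\R^2)$ such that $\cF\Phi$ is nonnegative, nonzero, and compactly supported in $\{\xi\eta<0\}$. In the weight $2$ discrete series, the Weyl element acts by a Hankel transform \cite[Chapter 6]{CPS}:
\[
W_{f_\Phi}(a)=-2\pi\int_{aa'>0}\sqrt{aa'}\,J_1(4\pi\sqrt{aa'})\,W_{f_{\cF\Phi}}(a')\,\frac{da'}{|a'|}.
\]
So $W_{f_\Phi}(a)=a\,w(a)$ for $a<0$, where $w$ is a Schwartz function on $(-\infty,0]$ with $w(0)\ne0$. Choose $\beta_0$ with $\widehat\beta_0\in C_c^\infty(\R)$ and $\beta_0(0)=1$. In the coordinates \eqref{eq:block}, put
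\[
H_\epsilon(X)=\epsilon^{-1}\beta_0(X'+t)\,\beta(t)\,\Phi(\epsilon\xi',\eta').
\]
Its Fourier transform has compact support. On this support, $|Y_{11}-Y_{22}|$ is bounded below independently of $\epsilon$, and $0<|Y_{12}Y_{21}|\ll\epsilon$. For small $\epsilon>0$, such $Y$ have distinct real eigenvalues and $(Y,e,ce^*)$ is regular.

Define $\phi_\epsilon(s(X,e,ce^*))=b(s)\alpha(c)H_\epsilon(X)$, where $s$ runs over a smooth local section of $G_2/G_1$ and $b\geq0$ is a bump function. Then $\widehat\phi_\epsilon$ has compact support in the regular set, which makes condition (2) automatic. Hence $\phi_\epsilon\in\cC_2$.

The point $(i,y,1)$ is conjugate to \eqref{eq:block} with
\[
c=2y_1,\qquad t=-X'=-y_2/y_1,\qquad \xi'\eta'=-(1+t^2).
\]
Note that $c^2(1+t^2)=4|y|_\C$. By \eqref{eq:descent} and \eqref{eq:star}, there is a constant $C\neq0$ such that
\[
W_{f(\phi_\epsilon,i)}(y)=C\,|y|_\C\,\alpha(c)\,\beta(t)\,w\bigl(-\epsilon(1+t^2)\bigr).
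\]
After division by $|y|_\C$, this converges in $\cS(\C)$ to $Cw(0)\alpha(c)\beta(t)$ as $\epsilon\to0$. This proves \eqref{eq:claim}.

By Hahn--Banach, it remains to consider a continuous functional on $\pi_\C$ that kills $A\cM$. It defines a tempered distribution $D$ on $\C$, and we must show that $D=0$ on $\C^\times$. Write $z=z_1+iz_2$. The Fourier transform in $z_1$ of the function $h$ in \eqref{eq:claim} is a multiple of $|y_1|\alpha(2y_1)\widehat\beta(-2y_1z_2)$. These functions span a dense subspace of $C_c^\infty(\{y_1z_2\ne0\})$. So the partial Fourier transform of $D$ is supported on $y_1z_2=0$. It has finite order, and hence $\partial_{z_1}^ND=0$ on $\C\smallsetminus\R$ for some $N$.

The same argument, with the same $N$, applies to every rotation of $D$. Near any $z\neq0$, the $N$th derivatives of $D$ in $N+1$ different directions therefore vanish. So $D$ is a polynomial in $z_1,z_2$ on $\C^\times$. The map $z\mapsto-1/z$ preserves $\cM$ and normalizes $A$, so $|z|_\C^{-2}D(-1/z)$ is a polynomial too. It tends to $0$ at infinity, and is therefore zero.
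\end{proof}

\begin{lemma}\label{lem:limit}
Let $R=\R^{r_1}\times\C^{r_2}\subset\gl_d(\R)$, with $d=r_1+2r_2$. The closed span of the vectors $f(\phi,X)$, for $\phi\in\cC_d$ and separable $X\in R$, contains $\pi_\R^{\otimes r_1}\otimes\cM^{\otimes r_2}$.
\end{lemma}

\begin{proof}
Let $M=\GL_1(\R)^{r_1}\times\GL_2(\R)^{r_2}$ be the block diagonal group containing $R^\times$. Let $\fm$ be its Lie algebra, $\fm^\perp$ the space of matrices with zero diagonal blocks, and $N$ the block upper unipotent group, with Lie algebra $\fn$. Put $X_1=(0,\dots,0,i,\dots,i)\in R$. Let $\phi_M$ be a product of functions from $\cC_1$ or $\cC_2$, one for each block. The vectors $f(\phi_M,X_1)$, formed block by block, span a dense subspace of $\pi_\R^{\otimes r_1}\otimes\cM^{\otimes r_2}$. It suffices to approximate them.

Multiplying a factor of $\phi_M$ by $\psi(a\tr X)$ does not change $f(\phi_M,X_1)$, and it translates the Fourier transform. So we may assume that the $Y$-support of $\widehat\phi_M$ consists of matrices with $d$ distinct real eigenvalues. The map $\fm^\perp\times\fm\to\gl_d$, $(Z,Y)\mapsto e^ZYe^{-Z}$, is then a diffeomorphism near the product of $0$ with this support. For a bump function $b$ with small support and $b(0)=1$, define
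\[
\widehat\phi\bigl(e^Z(Y,\xi,\eta)\bigr)=b(Z)\,\widehat\phi_M(Y,\xi,\eta).
\]
Then $\phi\in\cC_d$, and $\widehat\phi$ restricts to $\widehat\phi_M$ on $\fm$. Equivalently, $\phi_M$ is the integral of $\phi$ along $\fm^\perp$.

Let $X_0\in R$ have distinct real coordinates, so that its centralizer is $M$. Put
\[
X_\epsilon=X_0+\epsilon X_1,\qquad\phi_\epsilon(X,\xi,\eta)=\phi\bigl((X-X_0)/\epsilon,\xi,\eta\bigr)\in\cC_d .
\]
We show that $\epsilon^{-\dim\fm^\perp}f(\phi_\epsilon,X_\epsilon)$ tends to a nonzero multiple of $f(\phi_M,X_1)$ as $\epsilon\to0^+$.

In the integral defining $(\phi_\epsilon)_{X_\epsilon}$, write $s=onm$. Here $o$ represents a class in $\mathrm O(d)/(\mathrm O(d)\cap M)$, $n\in N$, and $m$ represents a class in $M/R^\times$. Put $Z=mX_1m^{-1}$, and change variables from $n$ to $\nu\in\fn$ by
\[
n(X_0+\epsilon Z)n^{-1}=X_0+\epsilon(Z+\nu).
\]
Then $dn=c_\epsilon\,\epsilon^{\dim\fn}d\nu$, where $c_\epsilon$ has a positive limit. The matrices $n^{\pm1}$ are polynomially bounded in $(Z,\nu)$, uniformly for small $\epsilon$, and tend to $1$. The first argument of $\phi$ becomes
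\[
\Xi=\epsilon^{-1}(oX_0o^{-1}-X_0)+o(Z+\nu)o^{-1}.
\]
The first summand is symmetric. Since $\tr(Z+\nu)^2=\tr X_1^2\le0$, the symmetric part of $Z+\nu$ is no larger than its antisymmetric part in the Euclidean norm. It follows that
\[
\|Z+\nu\|\le\sqrt2\,\|\Xi\|,\qquad \|oX_0o^{-1}-X_0\|\le3\epsilon\|\Xi\|.
\]
So the classes $o$ outside a fixed neighbourhood of $1$ contribute less than any power of $\epsilon$. Near $1$, write $o=\exp(\epsilon\kappa)$ with $\kappa\in\fm^\perp$ antisymmetric. Then $\|Z\|+\|\nu\|+\|\kappa\|\ll\|\Xi\|$, and dominated convergence applies in $\cS(R^2)$. Up to a positive constant, the limit of $\epsilon^{-\dim\fm^\perp}(\phi_\epsilon)_{X_\epsilon}$ is
\[
\int\phi\bigl(Z+\nu+[\kappa,X_0],\,m\xi,\,\eta m^{-1}\bigr)\,|\det m|^{-1}\,d\kappa\,d\nu\,dm .
\]
The map $(\kappa,\nu)\mapsto\nu+[\kappa,X_0]$ is a linear isomorphism onto $\fm^\perp$. So this is a positive multiple of $(\phi_M)_{X_1}$.
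\end{proof}

\subsection{Completing the proof of Proposition~\ref{prop:bc}}
We argue by induction on $d=[K:F]$, so Proposition~\ref{prop:poisson} is available for $\cV_d$. We may assume that $K$ has a complex place. Embed $K$ in $\gl_d(F)$, and write $K_v=K\otimes F_v$.

Fix a finite place $u$ of $F$ that is not special. By Lemma~\ref{lem:good}(1), there is a generic point $x_0\in\cV_d(F_u)$ whose matrix $X_0$ is a separable element of $K_u$. Let $h$ be the characteristic function of a small neighbourhood of $x_0$, and let $\phi_u=\psi(\lambda\tr X^2/2)h$ be good. Since $\tr X^2$ is constant on orbits, $\Orb(\phi_u;x_0)\neq0$. So $f_u=f(\phi_u,X)$ is nonzero and independent of $X$ in a neighbourhood $\mathcal U\subset K_u$ of $X_0$ consisting of separable elements. Put $\overline n(b)=\begin{psmallmatrix}1&0\\b&1\end{psmallmatrix}$, and choose $b_0\in F^\times$ so small at $u$ that $\gamma=\overline n(b_0)$ fixes $\phi_u$, and hence $f_u$.

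Let $\cN$ be the closed subspace of vectors $f_\infty\in\otimes_{w\mid\infty}\pi_w$ such that
\[
\theta\bigl(\gamma(f_\infty\otimes f_u\otimes f')\bigr)=\theta(f_\infty\otimes f_u\otimes f')
\]
for all vectors $f'$ at the remaining finite places.

\smallskip\noindent\emph{Step 1: $\cN$ contains $\otimes_{v\mid\infty}f(\phi_v,X_v)$ for all $\phi_v\in\cC_d$ and all separable $X_v\in K_v$.}

By weak approximation and continuity, we may assume that all $X_v$ equal a single $X\in K\cap\mathcal U$. Let $f'=\otimes f'_v$. At each finite $v\ne u$ there is a cuspidal $\phi_v$ with $f(\phi_v,X)=f'_v$. At almost all $v$, take the characteristic function of the integral points. Elsewhere, write $f'_v=f_\Phi$ and take a multiple of $1_\omega\otimes\Phi$. Here $\omega$ is the set of conjugates of a small neighbourhood of $X$ in $K_v$ under a small compact open subgroup fixing $\Phi$. Then $f(\phi_v,\cdot)$ equals $f'_v$ on that neighbourhood and vanishes off its conjugates, so $\phi_v$ is cuspidal.

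Only separable totally real polynomials contribute to $\Theta(\widehat\phi)$ and $\Theta(r(\gamma)\widehat\phi)$. So Proposition~\ref{prop:poisson} and \eqref{eq:fibre} give
\[
\Theta(r(\gamma)\phi)=\Theta(r(\gamma)\widehat\phi)=\Theta(\widehat\phi)=\Theta(\phi).
\]
This identity holds for any choice of $\phi_{u'}$ at a second nonspecial finite place $u'$. Let $P$ be the characteristic polynomial of $X$. Restrict $\phi_{u'}$ to matrices whose characteristic polynomial lies in a shrinking compact open neighbourhood of $P$. This commutes with $r(\gamma)$, and by absolute convergence the limit is $\Theta_P(r(\gamma)\phi)=\Theta_P(\phi)$. Now use \eqref{eq:fibre}.

\smallskip\noindent\emph{Step 2: invariance on an open set.}

Let $\cP=\prod_{w\text{ complex}}\PP^1(K_w)$, and let $\Omega\subset\cP$ be the product of the affine lines. Let $\sigma$ be the tensor product of the $\pi_w$ over the real places and the finite places not above $u$. Define a functional on $C^\infty(\cP)\otimes\sigma$ by
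\[
\Lambda(h\otimes f)=\theta([h]\otimes f\otimes f_u).
\]
We regard $\Lambda$ as a vector-valued distribution on $\cP$, and put $g\Lambda=\Lambda\circ g^{-1}$ for $g\in\GL_2(K)$. Write $g\sim g'$ if $g\Lambda=g'\Lambda$ on $g\Omega\cap g'\Omega$. This relation is symmetric and invariant under left multiplication. Elements of $B(K)$ that fix $f_u$ preserve both $\Lambda$ and $\Omega$.

The torus $A=B\cap\gamma^{-1}B\gamma$ fixes the two points $\infty$ and $\gamma^{-1}\infty$ of $\PP^1(F)$. Both $\theta$ and $\theta\circ\gamma$ are $A(K)$-invariant. So $\cN$ is stable under the elements of $A(K)$ that fix $f_u$, and these are dense in $A(K_\infty)$. Step 1 and Lemmas~\ref{lem:limit} and~\ref{lem:complex} now show that $\gamma^{-1}\sim1$. Hence $\overline n(b_0)\sim1$.

\smallskip\noindent\emph{Step 3: gluing.}

Conjugate by diagonal matrices close to $1$ at $u$. We obtain an open additive subgroup $L\subset K_u$ such that $\overline n(b')\sim1$ for all $b'\in K\cap(b_0+L)$. For $b\in K\cap L$, left invariance gives $\overline n(b')\sim\overline n(b)$ as well. The sets $\overline n(b')\Omega$ cover $\cP$, because each point lies outside only finitely many of them. Therefore $\overline n(b)\sim1$.

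Let $U\subset\GL_2(K_u)$ be a sufficiently small principal congruence subgroup, and let $\Gamma=\GL_2(K)\cap U$. Each element of $\Gamma$ is the product of such an $\overline n(b)$ with an element of $B(K)$ fixing $f_u$. So $g\sim g'$ for all $g,g'\in\Gamma$. The restrictions of $g\Lambda$ to $g\Omega$ thus glue, by a finite partition of unity, to a continuous $\Gamma$-invariant functional $\Lambda'$ on $C^\infty(\cP)\otimes\sigma$.

We check that $\Lambda'\neq0$. Choose $y_0\in K^\times$ with $W_{f_u}(y_0)\ne0$. Then choose $h\in C_c^\infty(\Omega)$ and $f\in\sigma$ such that the Whittaker function $W$ of $[h]\otimes f\otimes f_u$ is nonzero at $y_0$. The value of $\Lambda'$ on the upper unipotent translate of $h\otimes f$ by $b\in K_\infty$ is $\sum_yW(y)\psi(\tr by)$. This absolutely convergent series has a nonzero coefficient, so it does not vanish identically.

\smallskip\noindent\emph{Step 4: automorphy.}

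By weak approximation, $\GL_2(\A_K)=\GL_2(K)\GL_2(\A_K^u)U$. For a vector $f\in C^\infty(\cP)\otimes\sigma$ that is finite under the archimedean maximal compact subgroup, set
\[
\varphi_f(g_0gg_1)=\Lambda'(gf)\qquad\bigl(g_0\in\GL_2(K),\ g\in\GL_2(\A_K^u),\ g_1\in U\bigr).
\]
This is well defined by $\Gamma$-invariance. It is an automorphic form, since $\Lambda'$ is continuous and the archimedean representation has moderate growth and an infinitesimal character. Take an irreducible quotient $\Pi$ of the representation generated by a nonzero $\varphi_f$. Then $\Pi$ is automorphic and $\Pi_w\cong\pi_w$ for every $w\nmid u$.

If $\Pi$ were not cuspidal, it would be a constituent of the induction of a pair of Hecke characters \cite[\S10]{JL}. Their twists by $|\cdot|^{1/2}$ would be algebraic, because of the infinitesimal character of $\Pi$. The Tate module of $E_K$ would then be reducible over $\overline\Q_\ell$, contrary to Serre's open image theorem \cite{Ser72}. So $\Pi$ is cuspidal. Repeat the argument with another place in the role of $u$. Strong multiplicity one gives $\Pi\cong\pi_K$. \qed

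\section{The symmetric power $L$-functions}\label{s:sym}

In this section $F$ is an arbitrary number field. We show that modularity over all finite extensions forces the symmetric power $L$-functions to be entire, and we deduce their nonvanishing in Corollary~\ref{cor:nonvan}.

Let $\chi$ be a unitary Hecke character of $F$. Let $S$ be a finite set of places that contains the archimedean places, the places where $E$, $\chi$, or $\psi$ is ramified, and at least one nonspecial finite place $u$. For $\operatorname{Re}s>1$, put
\[
L^S(s,\Sym^nE\otimes\chi)=\prod_{v\notin S}\prod_{i=0}^n\bigl(1-\mu_v^{n-2i}\chi_v(\varpi_v)\,q_v^{-s}\bigr)^{-1}.
\]

\begin{theorem}\label{thm:sym}
Suppose that $E/F$ is locally induced and is modular over every finite extension of $F$. Then $L^S(s,\Sym^nE\otimes\chi)$ extends to an entire function for every $n\geq1$.
\end{theorem}

\subsection{Nilpotent orbital integrals}
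Take $d=n$, and now let $R=F[T]/(T^n)$. The regular orbits with $P=T^n$ correspond to the units $y=Q$ of $R$. Define
\[
Z_v(s,\phi_v)=\int_{R_v^\times}\Orb(\phi_v;T^n,y)\,\chi_v(y(0))\,|y(0)|^{s+n-1}\,d^\times y .
\]

\begin{lemma}\label{lem:zeta}
Let $v\notin S$, and let $L_v(s)$ be the Euler factor at $v$.
\begin{enumerate}
\item If $\phi_v$ is the characteristic function of $\cV_n(\cO_v)$, then $Z_v(s,\phi_v)=L_v(s)$.
\item Let $s_0\in\C$, and let $q_v$ be large in terms of $n$. There is a $\phi_v$ such that $\widehat\phi_v$ is supported on separable matrices and $Z_v(s,\phi_v)/L_v(s)$ is entire and nonzero at $s_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $v$. For nilpotent $X$, put $a=Q(0)=\eta X^{n-1}\xi$. Then $|\Delta|=|a|^n$. The measure $dg\,d^\times y$ is proportional to the invariant measure on the regular nilpotent orbit times $d\xi\,d\eta/|\delta_+\delta_-|$. That invariant measure is the average over $G(\cO)$ of the additive measure on the space $\fn$ of strictly upper triangular matrices \cite{Howe}.

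For $X\in\fn$, put $x_0=\eta_1$, $x_n=\xi_n$, and $x_i=X_{i,i+1}$ for $0<i<n$. The determinants $\delta_\pm$ are triangular, and
\[
\delta_+=\pm\prod_{i=0}^nx_i^{\,i},\qquad\delta_-=\prod_{i=0}^nx_i^{\,n-i},\qquad a=\prod_{i=0}^nx_i .
\]
Consequently, for a constant $C>0$,
\begin{equation}\label{eq:tate}
Z(s,\phi)=C\int_{G(\cO)}\int\phi\bigl(g(X,\xi,\eta)\bigr)\prod_{i=0}^n\mu^{n-2i}\chi(x_i)\,|x_i|^{s-1}\,dX\,d\xi\,d\eta\,dg,
\end{equation}
where $X$ runs over $\fn$. In case (1) this is a product of Tate integrals, and so a constant multiple of $L(s)$. The constant is $1$, as we see by letting $s\to+\infty$ in the definition of $Z$.

For (2), put $z_i(s)=\mu^{n-2i}\chi(\varpi)q^{-s}$ and
\[
D=\{i:0<i<n,\ z_i(s_0)=q^{-1}\}.
\]
Cut $\{1,\dots,n\}$ into $|D|+1$ blocks, with a cut after each element of $D$. Let $Y_0\in\gl_n(\cO)$ be block diagonal, with blocks that reduce to the companion matrices of distinct irreducible polynomials over the residue field. We place the ones of the companion matrices below the diagonal. Let $\phi$ be $\psi(\varpi^{-1}\tr Y_0X)$ times the characteristic function of $\cV_n(\cO)$. Then $\widehat\phi$ is supported on $-\varpi^{-1}Y_0+\gl_n(\cO)$, which consists of separable matrices.

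Fix $g$ in \eqref{eq:tate}, and let $\overline Y$ be the reduction of $g^{-1}Y_0g$. The integrals over the entries $X_{ij}$ with $j>i+1$ vanish unless $\overline Y$ is zero below its subdiagonal. In that case, compare with (1). The integral over $x_i$, for $0<i<n$, is unchanged if $\overline Y_{i+1,i}=0$. Otherwise the units contribute $-q^{-1}$ in place of $1-q^{-1}$, so the integral is $(z_i-q^{-1})/(1-z_i)$ in place of $(1-q^{-1})/(1-z_i)$. Thus
\[
\frac{Z(s,\phi)}{L(s)}=\int\prod_{i:\ \overline Y_{i+1,i}\neq0}\frac{z_i(s)-q^{-1}}{1-q^{-1}}\,dg,
\]
where the integral is over those $g$ for which $\overline Y$ is zero below its subdiagonal. This is a polynomial in $q^{-s}$.

At $s_0$, the integrand vanishes unless $\overline Y_{i+1,i}=0$ for all $i\in D$. When this holds, no other subdiagonal entry is zero, since the characteristic polynomial of $\overline Y$ has only $|D|+1$ irreducible factors. So the integrand takes a single nonzero value. It takes this value near $g=1$, and therefore the integral is nonzero.
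\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:sym}}
Fix $s_0\in\C$. We choose a cuspidal global test function as follows. At one place $u'\notin S$ with large residue field, use Lemma~\ref{lem:zeta}(2). At the other places outside $S$, use the characteristic function of the integral points. At each $v\in S$, take a nonnegative bump function at a generic point with $P=T^n$; such points exist by Lemma~\ref{lem:good}(1). At $u$, multiply the bump function by $\psi(\lambda\tr X^2/2)$ to make it good. This does not change its values at nilpotent $X$.

If the supports are small enough, then $Z_v(s,\phi_v)$ is entire and nonzero at $s_0$ for each $v\in S$. We now fix the finite factors, and will shrink the archimedean supports further below. For $y\in R_\A^\times$, put
\[
\Psi(y)=\sum_{\alpha\in R^\times}\prod_v\Orb(\phi_v;T^n,\alpha y_v).
\]
We claim that $\Psi(y)$ decays faster than any power of $|y(0)|$ as this norm tends to $0$ or to $\infty$. It vanishes for large $|y(0)|$, because $\phi$ has compact support.

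The function $\Psi$ is invariant under $R^\times$ and under a compact open subgroup of $R_{\A_f}^\times$ that depends only on $\phi_f$. As an algebraic group, $R^\times$ is the product of $\GL_1$ and a vector group. By compactness of the norm one idele class group and strong approximation for the vector group, it suffices to consider
\[
y=\tau\,y_f\,y_\infty .
\]
Here $\tau>0$ is a real scalar at the infinite places, $y_f$ lies in a finite subset of $\A_f^\times$, and $y_\infty$ lies in a compact subset of $R_\infty^\times$. These subsets depend only on $\phi_f$. Regard $y$ as a polynomial of degree less than $n$, and put
\[
\phi^y(X,\xi,\eta)=\phi\bigl(X,\xi,\eta\,y(X)\bigr).
\]

Shrink the archimedean supports so that all $y_\infty(X)$ are invertible on them. The finite factors confine $P$ to a lattice, so we may also arrange that only $P=T^n$ contributes to $\Theta(\phi^y)$. Then $\phi^y$ is cuspidal and good at $u$, and
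\[
\Psi(y)=\Theta(\phi^y)\prod_v\mu_v(y_v(0))^n .
\]
Because of the factor at $u'$, only separable polynomials contribute to $\Theta(\widehat{\phi^y})$ and $\Theta(\cF\widehat{\phi^y})$. So Proposition~\ref{prop:poisson}, Lemma~\ref{lem:cusp}, and \eqref{eq:fibre} give
\[
\Theta(\phi^y)=\Theta\bigl(\widehat{\phi^y}\bigr)=\Theta\bigl(\cF\widehat{\phi^y}\bigr).
\]
Put $\phi'=\cF\widehat{\phi^{y_fy_\infty}}$. These functions have finitely many finite parts, and their archimedean parts lie in a bounded set. We have
\[
\cF\widehat{\phi^y}(X,\xi,\eta)=\tau^{-n[F:\Q]}\,\phi'(X,\tau^{-1}\xi,\eta).
\]
Lemma~\ref{lem:conv} now shows that $\Psi(y)=O(\tau^A)$ for every $A$ as $\tau\to0$. This proves the claim.

It follows that
\[
\int_{R^\times\backslash R_\A^\times}\Psi(y)\,\chi(y(0))\,|y(0)|^{s+n-1}\,d^\times y
\]
is entire. For $\operatorname{Re}s>1$ it unfolds to $\prod_vZ_v(s,\phi_v)$; absolute convergence follows from \eqref{eq:tate}. By Lemma~\ref{lem:zeta}, this product is $L^S(s,\Sym^nE\otimes\chi)$ times an entire function that is nonzero at $s_0$. So the $L$-function is meromorphic on $\C$ and holomorphic at $s_0$. Since $s_0$ was arbitrary, the theorem follows. \qed

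\begin{coro}\label{cor:nonvan}
Under the hypotheses of Theorem~\ref{thm:sym}, the function $L^S(s,\Sym^nE\otimes\chi)$ has no zero with $\operatorname{Re}s\geq1$, and
\[
\sum_{N\fp\le x}\chi(\fp)\tr\Sym^n(x_\fp)=o(x/\log x).
\]
\end{coro}

\begin{proof}
We use Ingham's classical argument. After twisting $\chi$ by $|\cdot|^{it}$, it suffices to exclude a zero at $s=1$. Put $\rho=\Sym^nE\otimes\chi$. The function
\[
L^S\bigl(s,(1\oplus\rho)\otimes(1\oplus\overline\rho)\bigr)
=\zeta_F^S(s)^2\,L^S(s,\rho)\,L^S(s,\overline\rho)\prod_{j=1}^nL^S(s,\Sym^{2j}E)
\]
is a Dirichlet series with nonnegative coefficients and constant term $1$. If $L^S(1,\rho)=0$, then it is entire by Theorem~\ref{thm:sym}. By Landau's theorem it then converges everywhere, so its value at $s=-2$ is at least $1$. This contradicts $\zeta_F^S(-2)=0$. The estimate for the sum follows from the Tauberian theorem in \cite[Appendix to Chapter I]{Ser68}.
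\end{proof}

\section{Proving Sato--Tate over every number field}\label{s:ST}

In this section we remove the hypotheses on $E$ made above and prove the results of \S\ref{ss:main}. We write $G_K$ for the absolute Galois group of $K$.

\subsection{The totally real input}
We use Theorems 2 and 3 of Freitas, Le Hung, and Siksek \cite{FLS}. Let $E$ be an elliptic curve over a totally real field $K$, and let $p$ be an odd prime such that $E[p]$ is absolutely irreducible over $K(\zeta_p)$. These theorems say that $E$ is modular if $E[p]$ is modular, and that $E$ is always modular if $p=3$. By local--global compatibility for Hilbert modular forms, this is modularity in our sense.

\begin{lemma}\label{lem:real}
Let $E$ be a non-CM elliptic curve over a totally real field $F$. There is a totally real finite Galois extension $F'/F$ with the following property. Whenever $F\subset F_1\subset F'$ and $F'/F_1$ is cyclic, $E/F_1$ is locally induced and is modular over every totally real finite extension of $F_1$.
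\end{lemma}

\begin{proof}
Let $p$ be odd. If the mod $p$ image of an elliptic curve over a totally real field contains $\SL_2(\mathbb F_p)$, then this remains true over every totally real extension. Indeed, the smaller Galois group still contains every complex conjugation. So its image contains all $\SL_2(\mathbb F_p)$-conjugates of $\diag(1,-1)$, and products of two of these give all upper and lower unipotent matrices.

By \cite{Ser72}, choose a prime $\ell\geq7$ such that the mod $\ell$ image of $E$ contains $\SL_2(\mathbb F_\ell)$. Choose $E_0/\Q$ with surjective mod $3$ representation. Let $Y/F$ be the moduli curve of elliptic curves $E'$ with a symplectic isomorphism $E'[3\ell]\cong E_0[3]\times E[\ell]$. It is smooth and geometrically irreducible. The curve $E$ gives a point of $Y$ at each real place, because $E[3]$ and $E_0[3]$ are symplectically isomorphic over $\R$. By Moret-Bailly's theorem \cite{MB}, a variety with these properties has a point over a totally real extension $F'$.

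Let $E'/F'$ be such a point. Over any totally real extension of $F'$, the theorems quoted above show that $E'$ is modular, using $p=3$, and then that $E$ is modular, using $p=\ell$. Enlarge $F'$, keeping it totally real, so that it is Galois over $F$ and $E$ is semistable over it. This is possible by weak approximation and Krasner's lemma.

Now let $F'/F_1$ be cyclic. At a place of $F_1$ of potentially good reduction, $E$ acquires good reduction over an abelian extension. The local Weil group therefore acts through an abelian quotient, and the local component is a principal series. So $E/F_1$ is locally induced. If $K/F_1$ is totally real, then $E$ is modular over the cyclic extension $KF'$ of $K$. Its Tate module is absolutely irreducible over $KF'$, so $E$ is modular over $K$ by cyclic descent; see \cite{Lan} and \cite[\S1]{BGHT}.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
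We may enlarge $L$. The curve $E$ is a quadratic twist, by a character $\varepsilon$, of a curve defined over $F=\Q(j(E))$. Once $\varepsilon$ factors through $\Gal(L/K)$, the map $(x,\sigma)\mapsto(\varepsilon(\sigma)x,\sigma)$ preserves Haar measure. So we may assume that $E$ is defined over $F$. We may also assume that $L$ contains the field $F'$ of Lemma~\ref{lem:real}.

By the Peter--Weyl and Chebotarev theorems, it suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{N\fp\le x}\varphi(\Frob_\fp)\tr\Sym^n(x_\fp)=o(x/\log x)
\end{equation}
for all $n\geq1$ and all class functions $\varphi$ on $\Gal(L/K)$. By Artin's induction theorem, we may take $\varphi$ to be induced from a character $\chi$ of a cyclic subgroup $\Gal(L/K_1)$. Up to $O(\sqrt x)$, the sum is then the sum in Corollary~\ref{cor:nonvan} for $E/K_1$ and $\chi$.

Put $F_1=K_1\cap F'$. The group $\Gal(F'/F_1)$ is a quotient of $\Gal(L/K_1)$, so it is cyclic. By Lemma~\ref{lem:real} and Proposition~\ref{prop:bc}, $E/F_1$ is locally induced and is modular over every finite extension. The same is then true of $E/K_1$, and Corollary~\ref{cor:nonvan} gives \eqref{eq:goal}.
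\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Let $A/K$ be geometrically isogenous to $E^g$. Let $\rho$ be the representation of $G_K$ on $\operatorname{Hom}(E_{\overline K},A_{\overline K})\otimes\Q$. Its image $H$ is finite and preserves the positive definite form given by a polarization, so we may regard $H$ as a subgroup of $\mathrm O(g)$. Evaluation gives $V_\ell A\cong V_\ell E\otimes\rho$; compare \cite[\S2]{FG}.

By the open image theorem, the image of $G_K$ in $\GL_2\times H$ is Zariski dense. Hence $\ST(A)=\SU(2)\otimes H$, the image of $\SU(2)\times H$ under the tensor product, and $s_\fp$ is the class of $x_\fp\otimes\rho(\Frob_\fp)$. A surjection of compact groups carries Haar measure to Haar measure, so Theorem~\ref{thm:B} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The automorphisms of $C'$ are defined over $\Q$ and span $\mathrm M_3(\Q)$ in the endomorphism algebra of its Jacobian. So $\Jac C'$ is $\Q$-isogenous to $E^3$ for a non-CM elliptic curve $E/\Q$. The twists of $C_0$ over $K$ are the twists of $C'_K$ by continuous homomorphisms $\rho\colon G_K\to\{\pm1\}\times S_4$. Their Jacobians are geometrically isogenous to $E^3$, so (2) follows from Corollary~\ref{cor:C}.

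The twist by $\rho$ has Tate module $V_\ell E\otimes\rho$. Since $-1\in\SU(2)$, its Sato--Tate group is $\SU(2)\otimes H$, where $H$ is the projection of $\rho(G_K)$ to $S_4$. The component group is $H$. Isomorphic finite subgroups of $\SO(3)$ are conjugate, so two of these Sato--Tate groups are conjugate in $\USp(6)$ if and only if the groups $H$ are isomorphic. The subgroups of $S_4$ have nine isomorphism types:
\[
1,\quad \Z/2\Z,\quad \Z/3\Z,\quad \Z/4\Z,\quad (\Z/2\Z)^2,\quad S_3,\quad D_4,\quad A_4,\quad S_4 .
\]
Each is solvable, and hence is a Galois group over $K$ by Shafarevich's theorem. So all nine occur, which proves (1).
\end{proof}

\end{document}
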